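\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Be}{\mathrm{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Finite Morse index solutions in the plane]{A sharp threshold for finite Morse index solutions to the fractional Allen--Cahn equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}


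\begin{abstract}
We study bounded solutions of finite Morse index to the fractional Allen--Cahn equation $(-\Delta)^su=u-u^3$ in $\bR^2$, for all $s\in(0,1)$. We prove that all such solutions are one-dimensional if and only if $s<s_*$, where $s_*\approx0.458$ is the root of an explicit equation. For every $s\ge s_*$, the endpoint included, we show that the saddle solution has finite Morse index, and we determine which of the dihedral saddle solutions with $2k$ ends have this property. The proof builds a positive supersolution of the linearized equation from the rotational Jacobi field. For $s<\frac12$ we finally obtain that the number of ends of a finite index solution is bounded in terms of $s$ alone, and that its largest possible value is asymptotic to $(1-2s)^{-1/2}$ as $s\uparrow\frac12$.
\end{abstract}

\maketitle

\section{Introduction}

Interfaces between two phases of a material are often shaped by forces of long range. When these forces decay like a power of the distance, a standard model for the equilibria is the fractional Allen--Cahn equation
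\begin{equation}\label{AC}
(-\Delta)^su=u-u^3\quad\text{in }\bR^n,\qquad 0<s<1.
\end{equation}
At large scales the transition region of $u$ is governed by the classical perimeter if $s\ge\frac12$, and by the fractional perimeter of order $2s$ if $s<\frac12$; see \cite{CRS,SV}. A solution is called one-dimensional (1D) if it depends only on $x\cdot e$ for some unit vector $e$. In the spirit of De Giorgi's conjecture, one asks how much stability is needed to make a bounded solution 1D. A weak and natural assumption is that the Morse index is finite. It is the information that min-max constructions provide.

For the classical equation $-\Delta u=u-u^3$ in the plane, this assumption is well understood. \textsc{Dang, Fife and Peletier} \cite{DFP} constructed the saddle solution, whose zero set is a cross, and \textsc{Schatzman} \cite{Sch} studied its unstable directions. Saddle solutions with dihedral symmetry and $2k$ ends were found in \cite{ACM}. Solutions with finitely many ends have finite index \cite{KLP}, and \textsc{Wang and Wei} \cite{WW} proved the converse. Thus finite index allows any even number of ends.

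For \eqref{AC}, stable solutions in the plane are 1D for every $s$, by the work of \textsc{Cabr\'e and Sol\`a-Morales} \cite{CSM}, \textsc{Cabr\'e and Sire} \cite{CS}, and \textsc{Sire and Valdinoci} \cite{SiV}. For saddle-shaped solutions we refer to \textsc{Cinti} \cite{Cinti}, and for energy estimates under a finite index assumption with $s\ge\frac12$ to \cite{Energy}. In the range $s<\frac12$, \textsc{Dipierro, Serra and Valdinoci} \cite{DSV} proved that asymptotically flat solutions are 1D, and \textsc{Cabr\'e, Cinti and Serra} \cite{CCS} reduced the classification of stable solutions to that of stable nonlocal minimal cones. \textsc{Caselli, Florit-Simon and Serra} \cite{CFS} extended this reduction to finite index in dimensions $n\ge3$. In $\bR^3$ the relevant cones are flat for every order by a recent theorem of \textsc{Thompson} \cite{Tho}, so that finite index forces a 1D profile there.

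The plane is exceptional, because the cone at infinity is stable only away from its vertex. \textsc{Caselli} \cite{Cas} proved that such planar cones are half-planes when $s$ is sufficiently small, and pointed out that the cross is stable away from the vertex when $2s$ is close to $1$. These results concern sharp interfaces. They do not give the range of $s$ in which finite index solutions to \eqref{AC} are 1D, nor do they produce any finite index solution that is not. As far as we know, both questions have been open. The purpose of this paper is to answer them for all $s\in(0,1)$. Let $\Be$ be the Beta function and let $s_*\approx0.458$ be the root in $(0,\frac12)$ of
\begin{equation}\label{threshold}
\frac1{\cos\pi s}=\Theta(s):=1+\frac{2\,\Gamma(1+2s)}{\Gamma(1+s)^2}+\frac{\Be(\frac{1+s}2,\frac{1+s}2)}{\Be(1+s,1+s)}.
\end{equation}
Our main result, Theorem \ref{main}, says that
\begin{center}
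\emph{all bounded finite index solutions to \eqref{AC} in $\bR^2$ are 1D if and only if $s<s_*$.}
\end{center}
It also tells exactly when the saddle solution with $2k$ ends has finite index. For $s\ge\frac12$ this is so for every $k$. For $s<\frac12$, in contrast with the classical equation, the number of ends of a finite index solution has a bound that does not depend on the index, and we find its sharp asymptotics as $s\uparrow\frac12$.

The two implications need different arguments. For rigidity we use the method of \textsc{Cinti, Serra and Valdinoci} \cite{CSV}, in the form developed in \cite{CCS,CFS}: stability with respect to localized translations gives a BV estimate. Testing with $|\nabla u|$, as in \cite{SZ,SiV}, we then obtain a Hardy inequality on the cone at infinity, which we analyze by power functions as in \cite{DPW,Cas}. The converse is the harder part, since the second variation has to be bounded from below. Along an end of the saddle solution, the Hardy inequality of the cone has size $|x|^{-1-2s}$. The linearized potential, however, is known to agree with that of a flat layer only up to $O(|x|^{-2s})$, so a perturbation of the flat layer does not detect the threshold. We use instead the exact Jacobi field $\pt_\theta u$ in a ground state representation \cite{FLS}. We then discard the interactions between nearby circles and apply a second ground state representation in the radial variable. What remains depends only on the weak limit of $\pt_\theta u$, with errors that decay like a power. This leaves room for the logarithmic gain needed at $s=s_*$.

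Section \ref{sec2} contains the identities for the second variation and the study of the Hardy constant of a planar cone. In Section \ref{sec3} we show that this constant is nonnegative for the cones at infinity of a finite index solution. Section \ref{sec4} treats the saddle solutions and ends with the main theorem. Some explicit integrals are computed in Appendix \ref{appA}, and the saddle solutions are constructed in Appendix \ref{appB}.

\section{Second variation and the Hardy constant of a cone}\label{sec2}

We first fix the notation and record what finite index means far from the origin; see Section \ref{sec2.1}. In Section \ref{sec2.2} we attach a number $\Lambda(E)$ to each planar cone $E$ and study its sign.

\subsection{Morse index and ground state representation}\label{sec2.1}

Put $K(z):=|z|^{-2-2s}$ and
\[
Lu(x):=\mathrm{p.v.}\int_{\bR^2}\big(u(x)-u(y)\big)K(x-y)\ud y.
\]
After a dilation, \eqref{AC} with $n=2$ becomes
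\begin{equation}\label{eq}
Lu=u-u^3\quad\text{in }\bR^2.
\end{equation}
A solution always means a bounded classical solution. It is standard that such a function satisfies $|u|\le1$ and has bounded derivatives of every order. In double integrals, unprimed functions are evaluated at $x$, primed functions at $y$, and $K$ stands for $K(x-y)$. The positive constants $c,C$ may depend on $s$ and on the solution. The linearized operator and the second variation are
\[
J:=L+3u^2-1,\qquad Q(\xi):=\frac12\iint(\xi-\xi')^2K+\int(3u^2-1)\xi^2 .
\]

\begin{defn}
The Morse index of $u$ is the supremum of the dimensions of the subspaces of $C_c^\infty(\bR^2)$ on which $Q$ is negative definite.
\end{defn}

Let $g$ be smooth with $\int|g|(1+|x|)^{-2-2s}<\infty$, and let $\eta$ be Lipschitz with compact support. Expanding the square gives the ground state representation
\begin{equation}\label{GS}
Q(g\eta)=\frac12\iint gg'(\eta-\eta')^2K+\int\eta^2g\,Jg.
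\end{equation}
Since $J\pt_iu=0$, it follows that for $g=\pt_iu$ and for $g=\nabla u$,
\begin{equation}\label{SZ}
Q(|g|\eta)=\frac12\iint g\cdot g'\,(\eta-\eta')^2K-\iint\big(|g||g'|-g\cdot g'\big)\eta\eta'K.
\end{equation}

\begin{lem}\label{almost}
If $u$ has finite Morse index, then there are $R_0$ and $C$ such that
\[
Q(\xi)\ge-C\Big(\int|\xi|\,|x|^{-2-2s}\ud x\Big)^2
\]
for every Lipschitz $\xi$ with compact support in $\{|x|>R_0\}$.
\end{lem}

\begin{proof}
By density we may take $\xi$ smooth. Let $v_1,\dots,v_m$ span a negative subspace of maximal dimension, with $Q(v_i,v_j)=-\delta_{ij}$, and choose $R_0$ so that all $v_i$ are supported in $B_{R_0/2}$. On the $Q$-orthogonal complement of this subspace we have $Q\ge0$. Hence $Q(\xi)\ge-\sum_iQ(\xi,v_i)^2$. The supports are disjoint, so $Q(\xi,v_i)=-\iint\xi v_i'K$, and the estimate follows.
\end{proof}

\subsection{The Hardy constant and its sign}\label{sec2.2}

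If $x$ and $y$ make an angle $\theta$ and $|y|=e^\tau|x|$, then
\begin{equation}\label{polar}
K(x-y)=(|x||y|)^{-1-s}\,w(\tau,\theta),\qquad w(\tau,\theta):=(2\cosh\tau-2\cos\theta)^{-1-s}.
\end{equation}
For $0<\theta<2\pi$ and $\beta\in\{0,s,1-s\}$ set
\[
A_\beta(\theta):=\int_\bR\cosh(\beta\tau)\,w(\tau,\theta)\ud\tau .
\]
These functions are symmetric about $\pi$ and strictly decreasing on $(0,\pi]$. In the rest of this section $s<\frac12$, and we put
\[
H:=\int_\bR(\cosh s\tau-1)\,w(\tau,0)\ud\tau,\qquad \tilde H:=\int_\bR\big(\cosh((1-s)\tau)-1\big)\,w(\tau,0)\ud\tau .
\]
The next lemma is proved in Appendix \ref{appA}.

\begin{lem}\label{integrals}
Let $b_s:=\Be(1+s,1+s)$. Then
\begin{enumerate}[(i)]
\item $A_0(\pi)=b_s$, $A_s(\pi)=\frac1{1+2s}$, $A_{1-s}(\pi)=\frac1{2s(1+2s)}$ and $A_0(\frac\pi2)=\frac12\Be(\frac{1+s}2,\frac{1+s}2)$;
\item $A_{1-s}(\theta)-\cos\theta\,A_s(\theta)=\frac1{2s}$ and $\tilde H=H+\frac1{2s}$;
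\item $H=\frac{b_s}{\cos\pi s}-\frac1{1+2s}$;
\item $A_0(\theta)\ge b_s\,\omega(\theta)$, where $\omega(\theta):=\frac{\pi-\theta}{\sin\theta}$ is convex on $(0,2\pi)$ and $\omega\ge1$.
\end{enumerate}
\end{lem}

Let $E\subset\bR^2$ be a cone bounded by $N\ge2$ rays. Then $N$ is even. We number the rays counterclockwise modulo $N$, and write $\theta_{ij}\in(0,2\pi)$ for the angle from the $i$-th ray to the $j$-th. The inner normals satisfy $\nu_i\cdot\nu_j=(-1)^{i-j}\cos\theta_{ij}$. The cone is called stationary if its fractional mean curvature $\mathrm{p.v.}\int(1_{E^c}-1_E)(y)K(x-y)\ud y$ vanishes on $\pt E\setminus\{0\}$. Define
\begin{equation}\label{Lambda}
\Lambda(E):=H+\frac1N\sum_{i\ne j}\Big((-1)^{i-j}\cos\theta_{ij}\,A_s(\theta_{ij})-A_0(\theta_{ij})\Big).
\end{equation}
By Lemma \ref{integrals} (ii) and $\sum_{j\ne i}(-1)^{i-j}=-1$, we also have
\begin{equation}\label{Lambda2}
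\Lambda(E)=\tilde H+\frac1N\sum_{i\ne j}\Big((-1)^{i-j}A_{1-s}(\theta_{ij})-A_0(\theta_{ij})\Big).
\end{equation}
We write $\Lambda_k(s)$ for the value of $\Lambda$ at the equiangular cone $\{\sin k\theta>0\}$, which has $2k$ rays.

\begin{prop}\label{cones}
Equation \eqref{threshold} has exactly one root $s_*$ in $(0,\frac12)$, and $s_*>\frac38$. Moreover:
\begin{enumerate}[(i)]
\item $\Lambda_2(s)\ge0$ if and only if $s\ge s_*$.
\item If $s<s_*$, a stationary cone with $\Lambda(E)\ge0$ is a half-plane.
\item If $\Lambda(E)\ge0$, then $N\le1+1/\cos\pi s$.
\item Given $\eps>0$, the following holds for $s$ close to $\frac12$. If $\Lambda(E)\ge0$, then $N\le(1+\eps)(1-2s)^{-1/2}$. If $2k\le(1-\eps)(1-2s)^{-1/2}$, then $\Lambda_k(s)\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
Step 1. The cross. By \eqref{Lambda} and Lemma \ref{integrals},
\[
\Lambda_2(s)=H-2A_0(\tfrac\pi2)-A_s(\pi)-A_0(\pi)=b_s\Big(\frac1{\cos\pi s}-\Theta(s)\Big).
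\]
Let $\psi$ be the digamma function, which is increasing. The second term of $\Theta$ has logarithmic derivative $2\psi(1+2s)-2\psi(1+s)\in[0,2]$. The third term is increasing by \eqref{hyper} with $\theta=\frac\pi2$, and its logarithmic derivative is at most $2\psi(2+2s)-2\psi(1+s)\le3$. Since $\Be(\frac34,\frac34)\le\Be(\frac12,\frac12)^{1/2}=\sqrt\pi$ by the Cauchy--Schwarz inequality, we get
\begin{equation}\label{Thetabound}
3+\pi=\Theta(0)\le\Theta(s)\le\Theta(\tfrac12)\le1+\frac8\pi(1+\sqrt\pi)<8.1 .
\end{equation}
Wherever $1/\cos\pi s\ge3+\pi$, the logarithmic derivative of $1/\cos\pi s$ is $\pi\tan\pi s>6\pi$. Therefore $1/\cos\pi s-\Theta(s)$ changes sign exactly once, from negative to positive, at a point $s_*>\frac38$. This proves (i).

Step 2. Many rays. Let $f\ge0$ be symmetric about $\pi$ and nonincreasing on $(0,\pi]$. With $1\le m\le N-1$, we have
\begin{equation}\label{alt}
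\sum_{m\text{ even}}f(\theta_{i,i+m})\le\sum_{m\text{ odd}}f(\theta_{i,i+m}).
\end{equation}
Indeed, compare an even $m$ with $m-1$ if $\theta_{i,i+m}\le\pi$, and with $m+1$ otherwise. Apply \eqref{alt} to $f=A_{1-s}-A_{1-s}(\pi)$ in \eqref{Lambda2}. By Lemma \ref{integrals}, $\tilde H-A_{1-s}(\pi)=b_s/\cos\pi s$. The average of $\theta_{i,i+m}$ over $i$ is $2\pi m/N$, so Lemma \ref{integrals} (iv) and Jensen's inequality yield
\begin{equation}\label{many}
\Lambda(E)\le b_s\Big(\frac1{\cos\pi s}-\sum_{m=1}^{N-1}\omega\big(\tfrac{2\pi m}N\big)\Big).
\end{equation}
This gives (iii). For $N\ge6$ the sum is at least $2\omega(\frac\pi3)+2\omega(\frac{2\pi}3)+1=1+4\pi/\sqrt3>8.2$. By \eqref{Thetabound}, $\Lambda(E)<0$ whenever $N\ge6$ and $s<s_*$.

Step 3. Two or four rays. Put $F(\theta):=\int_\theta^\pi A_{1-s}$, so that $F$ is decreasing and $F(2\pi-\theta)=-F(\theta)$. In polar coordinates, stationarity reads
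\[
\sum_{m=1}^{N-1}(-1)^mF(\theta_{i,i+m})=0\quad\text{for all }i.
\]
If $N=2$, then $\theta_{12}=\pi$ and $E$ is a half-plane. If $N=4$ and the consecutive angles are $\alpha_1,\dots,\alpha_4$, two of these equations give
\[
F(\alpha_1)-F(\alpha_4)=F(\alpha_2)-F(\alpha_3)=F(\alpha_1+\alpha_2).
\]
Suppose that $l:=\pi-\alpha_1-\alpha_2>0$. Then $\alpha_4\ge\alpha_1+l$ or $\alpha_3\ge\alpha_2+l$. In the first case
\[
F(\alpha_1)-F(\alpha_4)\ge\int_{\alpha_1}^{\alpha_1+l}A_{1-s}>\int_{\pi-l}^\pi A_{1-s}=F(\alpha_1+\alpha_2),
\]
which is impossible, and the second case is excluded in the same way. Hence any two consecutive angles have sum at least $\pi$, and so exactly $\pi$. The equations now show that all four angles are equal. Together with Steps 1 and 2, this proves (ii).

Step 4. The limit $s\uparrow\frac12$. Let $d(\theta):=\min\{\theta,2\pi-\theta\}$. As $d\to0$, we have $d^{1+2s}A_\beta\to\int_\bR(1+\tau^2)^{-1-s}\ud\tau$ uniformly in $s\in[\frac14,\frac12]$, and this integral equals $2$ at $s=\frac12$. Thus for every $\delta>0$ and all $s$ close to $\frac12$,
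\[
|A_\beta-2d^{-1-2s}|\le\delta\,d^{-1-2s}+C_\delta .
\]
By \eqref{Lambda2} and \eqref{alt},
\[
|\Lambda(E)-\tilde H+4X|\le4\delta X+2C_\delta N,\qquad X:=\frac1N\sum_{i-j\text{ odd}}d(\theta_{ij})^{-1-2s}.
\]
The function $d^{-1-2s}$ is convex, so for given $N$ the quantity $X$ is least for the equiangular cone. As $N\to\infty$ and $s\to\frac12$, this least value is
\[
(1+o(1))\,2\Big(\frac N{2\pi}\Big)^{1+2s}\frac{\pi^2}8=(1+o(1))\frac{N^{1+2s}}{16}.
\]
On the other hand, $b_{1/2}=\frac\pi8$ gives $\tilde H=\frac{1+o(1)}{4(1-2s)}$. Since $(1-2s)^{-1/(1+2s)}=(1+o(1))(1-2s)^{-1/2}$, we obtain (iv).
\end{proof}

\section{Finite Morse index implies a nonnegative Hardy constant}\label{sec3}

Throughout this section $s<\frac12$ and $u$ is a solution to \eqref{eq} of finite Morse index. We bound its total variation and its energy, and then pass to the limit in \eqref{SZ} along a blow-down sequence. Bounds of this type are contained in \cite{CCS,CFS}. In the plane they have short proofs, which we include.

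\subsection{BV estimate}

\begin{lem}\label{BV}
We have $\int_{B_R}|\nabla u|\le CR$ for all $R\ge1$.
\end{lem}

\begin{proof}
Step 1. One annulus. Let $R\ge2R_0$ be large, $D:=B_{2R}\setminus B_R$ and $\hat D:=B_{4R}\setminus B_{R/2}$. Take $0\le\eta\le1$ supported in the interior of $\hat D$, with $\eta=1$ on $D$ and $|\nabla\eta|\le C/R$. Let $g=\pt_iu$. By symmetry, the first term on the right of \eqref{SZ} equals
\[
\int_{\hat D}g(x)\int\pt_iu(y)\,k_x(y)\ud y\ud x,\qquad k_x(y):=\big(\eta(x)-\eta(y)\big)_+^2K(x-y).
\]
Because $s<\frac12$, we have $\|\nabla k_x\|_{L^1}\le CR^{-1-2s}$. After an integration by parts in $y$, this term is at most $CR^{-1-2s}\int_{\hat D}|g|$. The error in Lemma \ref{almost} obeys the same bound, since $\int_{\hat D}|g|\le CR^2$. Now $|g||g'|-gg'=2(g_+g'_-+g_-g'_+)$ and $K\ge cR^{-2-2s}$ on $D\times D$. Hence
\[
\Big(\int_Dg_+\Big)\Big(\int_Dg_-\Big)\le CR\int_{\hat D}|g|.
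\]
The two factors on the left differ by $|\int_D\pt_iu|\le CR$.

Step 2. Absorption. Let $m_j:=2^{-j}\int_{B_{2^{j+1}}\setminus B_{2^j}}|\nabla u|$, so that $m_j\le C2^j$. Step 1 gives
\[
m_j\le C+C(m_{j-1}+m_j+m_{j+1})^{1/2}
\]
for large $j$, and thus for all $j\ge1$ after increasing $C$. For fixed $j_0$, the number $M:=\sup_{j\ge0}4^{-|j-j_0|}m_j$ is finite and satisfies $M\le C+C\sqrt M$. So $m_{j_0}\le C$ independently of $j_0$, and the lemma follows by summation.
\end{proof}

\subsection{Energy estimate}

\begin{lem}\label{energy}
For all $R\ge1$,
\begin{equation}\label{en}
\int_{B_R}\int_{\bR^2}(u-u')^2K+\int_{B_R}(1-u^2)^2\le CR^{2-2s}.
\end{equation}
\end{lem}

\begin{proof}
Lemma \ref{BV} gives $\int_{B_R}|u(x+z)-u(x)|\ud x\le CR\min\{|z|,R\}$, and therefore
\[
\int_{B_R}\int_{\bR^2}|u-u'|K\le CR^{2-2s}.
\]
This bounds the first term in \eqref{en}. By the equation it also bounds $\int_{B_R}|u-u^3|$, which controls the second term on $\{|u|\ge\frac12\}$.

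To treat $\{|u|<\frac12\}$, fix $\rho$ and $\xi\in C_c^\infty(B_\rho)$ with $\frac12\iint(\xi-\xi')^2K<\frac14\int\xi^2$. We claim that $\int_{B_\rho(x)}|\nabla u|\ge c$ whenever $|x|$ is large and $|u(x)|<\frac12$. Otherwise there are $|x_j|\to\infty$ such that $u(x_j+\cdot)$ converges uniformly in $B_\rho$ to a constant $a$ with $3a^2-1\le-\frac14$. Then $Q(\xi(\cdot-x_j))$ has a negative limit, contrary to Lemma \ref{almost}. Integrating the claim in $x$ and using Lemma \ref{BV}, we find $|B_R\cap\{|u|<\frac12\}|\le CR$.
\end{proof}

\subsection{The cone at infinity}

We quote two results. The first is the convergence theorem of \textsc{Millot, Sire and Wang} \cite{MSW}, where the limit is homogeneous by the monotonicity formula of \cite{CC}; see also the blow-down analysis in \cite{CCS}. The second is the symmetry theorem of \cite{DSV}.

\begin{lem}\label{quoted}
Let $s<\frac12$ and let $v$ be a solution to \eqref{eq}.
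\begin{enumerate}[(i)]
\item Suppose that $v$ satisfies \eqref{en}. Then every sequence $R_j\to\infty$ has a subsequence along which $v(R_j\,\cdot)\to1_E-1_{E^c}$ in $L^1_{\rm loc}(\bR^2)$ and locally uniformly in $\bR^2\setminus\pt E$. Here $E$ is a cone, possibly $\emptyset$ or $\bR^2$, which is stationary for the fractional perimeter of order $2s$.
\item Suppose that for each $\eps>0$ and all large $R$ there is a unit vector $e$ such that $|v(x)-\sgn(x\cdot e)|\le\eps$ on $B_R\cap\{|x\cdot e|\ge\eps R\}$. Then $v$ is 1D.
\end{enumerate}
\end{lem}

We call a cone as in (i) a blow-down. If a blow-down of $u$ is $\emptyset$ or $\bR^2$, uniform convergence near the origin forces $u\equiv-1$ or $u\equiv1$. Any other blow-down of $u$ has locally finite perimeter by Lemma \ref{BV}. It is therefore bounded by finitely many rays, which we call ends, and it is stationary in the sense of Section \ref{sec2.2}.

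\begin{prop}\label{hardy}
If $u\not\equiv\pm1$, then $\Lambda(E)\ge0$ for every blow-down $E$ of $u$.
\end{prop}

\begin{proof}
Step 1. We show that for $0\le\eta\in C_c^\infty(\bR^2\setminus\{0\})$,
\begin{equation}\label{conestab}
\iint_{\pt E\times\pt E}\Big(\frac12\,\nu\cdot\nu'\,(\eta-\eta')^2-(1-\nu\cdot\nu')\eta\eta'\Big)K\ud\cH^1\ud\cH^1\ge0 .
\end{equation}
Let $v_j:=u(R_j\,\cdot)$, and apply Lemma \ref{almost} to $|\nabla u|\,\eta(\cdot/R_j)$. By Lemma \ref{BV} the error is $O(R_j^{-2-4s})$, whereas the terms of \eqref{SZ} scale like $R_j^{-2s}$. Thus
\begin{equation}\label{resc}
\iint\big(|\nabla v_j||\nabla v_j'|-\nabla v_j\cdot\nabla v_j'\big)\eta\eta'K\le\frac12\iint\nabla v_j\cdot\nabla v_j'\,(\eta-\eta')^2K+o(1).
\end{equation}
The measures $\nabla v_j\ud x$ converge weakly to $2\nu\cH^1|_{\pt E}$, and their mass in $B_\rho$ is at most $C\rho$ for $\rho\ge1$. Along a subsequence, $|\nabla v_j|\ud x$ converges weakly to a measure $\mu\ge2\cH^1|_{\pt E}$.

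Split $K$ by a smooth cutoff at $|x-y|\sim\delta$. On the left of \eqref{resc} the near part is nonnegative and we drop it. On the right the near part is $O(\delta^{1-2s})$ uniformly in $j$, by an integration by parts in $y$ as in Lemma \ref{BV}. The far parts have continuous kernels and uniformly small tails, so they converge. Using $\mu\ge2\cH^1|_{\pt E}$ and letting $\delta\to0$, we get \eqref{conestab}.

Step 2. Take $\eta(x)=|x|^sf(\log|x|)$, where $0\le f\in C_c^\infty(\bR)$ and $\|f\|_{L^2}=1$. By \eqref{polar}, and with $\theta_{ii}:=0$, inequality \eqref{conestab} becomes
\[
\sum_{i,j}\int_\bR\Big(\nu_i\cdot\nu_j\cosh s\tau-\int_\bR f(a)f(a+\tau)\ud a\Big)w(\tau,\theta_{ij})\ud\tau\ge0 .
\]
The inner integral differs from $1$ by at most $\min\{1,\tau^2\|\frac{\mathrm df}{\mathrm da}\|_{L^2}^2\}$. We let $\|\frac{\mathrm df}{\mathrm da}\|_{L^2}\to0$ by dilating $f$. Dominated convergence gives $N\Lambda(E)\ge0$.
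\end{proof}

\section{Saddle solutions of finite Morse index}\label{sec4}

We now prove the converse for solutions with dihedral symmetry. Section \ref{sec4.1} describes these solutions and their rotational Jacobi field. In Section \ref{sec4.2} this field is turned into a supersolution near infinity, and Section \ref{sec4.3} draws the conclusions. We use polar coordinates $(r,\theta)$ and set $\theta_j:=j\pi/k$ and $\Gamma_k:=\{\sin k\theta=0\}$.

\subsection{Saddle solutions and the rotational Jacobi field}\label{sec4.1}

The proof of the following lemma is given in Appendix \ref{appB}.

\begin{lem}\label{saddle}
For every $s\in(0,1)$ and $k\ge2$ there is a solution $u_k$ to \eqref{eq} such that
\begin{enumerate}[(i)]
\item $u_k$ is odd across the lines $\{\sin k\theta=0\}$ and even across the lines $\{\cos k\theta=0\}$;
\item $u_k$ is nondecreasing in $\theta$ for $|\theta|\le\frac\pi{2k}$;
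\item $1-|u_k|+|\nabla u_k|+|D^2u_k|\le C\dist(\cdot,\Gamma_k)^{-2s}$.
\end{enumerate}
\end{lem}

We call $u_k$ the saddle solution with $2k$ ends. Its rescalings converge to $\sgn(\sin k\theta)$, so it is not 1D. From now on $u=u_k$ and $g:=\pt_\theta u$. By (i) and (ii),
\begin{equation}\label{gmass}
g\cos k\theta\ge0,\qquad\int_0^{2\pi}|g(\rho,\theta)|\ud\theta\le4k\quad\text{for all }\rho>0.
\end{equation}
In particular $Lg$ is well defined, and rotation invariance gives $Jg=0$. For $0<\alpha<\frac\pi{2k}$, property (iii) shows that
\[
(-1)^j\int_{\theta_j-\alpha}^{\theta_j+\alpha}g(\rho,\theta)\ud\theta\ge2-C(\alpha\rho)^{-2s}.
\]
Combined with \eqref{gmass}, this yields, for every Lipschitz function $f$ on the circle,
\begin{equation}\label{conc}
\Big|\int_0^{2\pi}g(\rho,\theta)f(\theta)\ud\theta-2\sum_{j=0}^{2k-1}(-1)^jf(\theta_j)\Big|\le C\big(\alpha+(\alpha\rho)^{-2s}\big)\|f\|_{\rm Lip},
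\end{equation}
where $\|f\|_{\rm Lip}$ includes the supremum norm.

\subsection{A supersolution near infinity}\label{sec4.2}

In this subsection we assume that
\begin{equation}\label{hyp}
s\ge\tfrac12,\qquad\text{or}\qquad s<\tfrac12\ \text{ and }\ \Lambda_k(s)\ge0.
\end{equation}
Equiangular cones are stationary by symmetry, so Proposition \ref{cones} gives $s>\frac38$.

We first replace $g$ by a positive function. Choose $\chi\in C^\infty(\bR^2)$ with $|\chi|\le1$ and $\chi\cos k\theta\ge0$, which changes sign under the rotation by $\pi/k$. For $r\ge1$ we require that $\chi$ depends only on $\theta$ and equals $(-1)^j$ for $\theta$ near $\theta_j$. Let $\zeta:\bR\to[0,1]$ be smooth and even, with $\zeta=0$ on $[-1,1]$ and $\zeta=1$ outside $(-2,2)$. Define
\[
\Psi:=\chi g+h>0,\qquad h:=e^{-r^2}+r^{-1/2}\zeta\big(r^{1/4}\sin k\theta\big).
\]
The corrector $h$ is negligible near $\Gamma_k$. Away from $\Gamma_k$ it exploits the convexity of the potential at $\pm1$.

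The radial weight is
\[
\varphi(\rho):=\rho^{s-1}(\log\rho)^{1/2}\ \text{ for }\rho\ge e,\qquad\varphi(\rho):=e^{s-1}\ \text{ for }\rho\le e .
\]
It will act only on pairs of points in the symmetric set
\[
\cP:=\Big\{(x,y):\ \Big|\log\frac{|y|}{|x|}\Big|>\delta\big(\min\{|x|,|y|\}\big)\Big\}.
\]
Here $\delta(\rho):=\min\{1,\rho^{-1/50}\}$ if $s<\frac12$, while for $s\ge\frac12$ we take $\delta$ to be a small constant, fixed in the proof below. Finally, put
\[
T(x):=J\Psi(x)+\int_{\{y:\,(x,y)\in\cP\}}\Psi(y)\Big(1-\frac{\varphi(|y|)}{\varphi(|x|)}\Big)K(x-y)\ud y .
\]

\begin{lem}\label{super}
Under assumption \eqref{hyp}, $T(x)\ge0$ for all large $|x|$.
\end{lem}

\begin{proof}
Write $r=|x|$, $\rho=|y|$, $t=\rho/r=e^\tau$ and $\delta=\delta(r)$, so that $\delta^{-1}\le Cr^{1/50}$. We denote by $\eps$ positive exponents that depend only on $s$. For large $r$,
\begin{equation}\label{basic}
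\frac{\varphi(\rho)}{\varphi(r)}\le C(1+t^{s-1}),\qquad\text{and}\qquad|x-y|\ge c\,\delta\,r(1+t)\ \text{ if }(x,y)\in\cP .
\end{equation}

Step 1. The corrector. We have $|D^ih|\le Cr^{-1/2-3i/4}$ for $i\le2$. Splitting the integral that defines $Lh$ at $|x-y|=r^{3/4}$, we obtain
\[
|Lh|\le Cr^{-1/2-3s/2}=Cr^{-2s-(1-s)/2}.
\]
Where the $\zeta$-term does not vanish, $\dist(x,\Gamma_k)\ge cr^{3/4}$, and so $3u^2-1\ge1$ for large $r$. By \eqref{basic}, the contribution of $h$ to the integral in $T$ is $O(\delta^{-4}r^{-2s-1/2})$. Since $Jg=0$ and therefore $J(\chi g)=\mathrm{p.v.}\int g'(\chi-\chi')K\ud y$, we arrive at
\begin{equation}\label{Tlow}
T(x)\ge r^{-1/2}\zeta\big(r^{1/4}\sin k\theta\big)+\mathrm{p.v.}\int g(y)\Phi(y)K(x-y)\ud y-Cr^{-2s-\eps},
\end{equation}
where
\[
\Phi(y):=\chi(x)-\chi(y)+\chi(y)\Big(1-\frac{\varphi(\rho)}{\varphi(r)}\Big)1_\cP(x,y).
\]

Step 2. The region $|\sin k\theta|\ge2r^{-1/4}$. Here the first term in \eqref{Tlow} equals $r^{-1/2}$, and we check that the integral is $o(r^{-1/2})$. By \eqref{gmass} and \eqref{basic}, the part containing $1_\cP$ is $O(\delta^{-4}r^{-2s})$. This is $o(r^{-1/2})$ because $2s>\frac34$.

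In the part containing $\chi(x)-\chi(y)$, the set $|x-y|\ge cr$ contributes $O(r^{-2s})$ by \eqref{gmass}. If $c$ is small, then either $\chi$ is constant in $B_{cr}(x)$, or this ball is at distance at least $cr$ from $\Gamma_k$. In the latter case $|g|+|\nabla g|\le Cr^{1-2s}$ in the ball by Lemma \ref{saddle} (iii), and $|\nabla\chi|+|D^2\chi|\le C/r$ there. Taylor's formula bounds the contribution of $|x-y|<1$ by $Cr^{-2s}$. The contribution of $1\le|x-y|<cr$ is at most
\[
Cr^{-2s}\int_1^{r}\sigma^{-2s}\ud\sigma\le C\big(r^{1-4s}+r^{-2s}\log r\big)=o(r^{-1/2}),
\]
again because $s>\frac38$. Thus $T(x)>0$ in this region for large $r$.

Step 3. Reduction to the rays when $|\sin k\theta|<2r^{-1/4}$. After a rotation by a multiple of $\pi/k$, we may assume that $|\theta|\le Cr^{-1/4}$. Then $\chi(x)=1$, and $|x-y|\ge c\delta r(1+t)$ wherever $\Phi(y)\ne0$. By \eqref{gmass} and \eqref{basic}, the disc $\rho\le\sqrt r$ contributes $O(r^{-2s-1/2})$ to the integral in \eqref{Tlow}.

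For $\rho>\sqrt r$, the function $\Phi K$ has Lipschitz norm at most
\[
C\delta^{-5}(1+t^{s-1})\big(r(1+t)\big)^{-2-2s}
\]
with respect to the angles of $y$ and of $x$. We move $x$ to the ray $\theta=0$ and apply \eqref{conc} with $\alpha=r^{-1/4}$. Here $\alpha+(\alpha\rho)^{-2s}\le2r^{-3/16}$. After integration against $\rho\ud\rho$, the total error is $O(\delta^{-5}r^{-3/16}r^{-2s})=O(r^{-2s-\eps})$.

Put $\ell:=\log r$. For $\rho>\sqrt r$ we have $\varphi(\rho)/\varphi(r)=e^{(s-1)\tau}(1+\tau/\ell)^{1/2}$. By \eqref{polar}, $K\rho\ud\rho=r^{-2s}e^{(1-s)\tau}w(\tau,\theta_j)\ud\tau$ on the $j$-th ray. Consequently
\begin{equation}\label{rays}
\begin{aligned}
\frac12r^{2s}T(x)\ge{}&\sum_{j=1}^{2k-1}\big((-1)^j-1\big)A_{1-s}(\theta_j)\\
&+\sum_{j=0}^{2k-1}\int_P\Big(e^{(1-s)\tau}-\Big(1+\frac\tau\ell\Big)^{1/2}\Big)w(\tau,\theta_j)\ud\tau-Cr^{-\eps},
\end{aligned}
\end{equation}
where $P:=\{\tau>-\ell/2:\ |\tau|>\delta(\min\{r,re^\tau\})\}$.

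Step 4. The sign of \eqref{rays}. By concavity,
\[
\Big(1+\frac\tau\ell\Big)^{1/2}\le1+\frac\tau{2\ell}-c\,\frac{\tau^2}{\ell^2}1_{\{|\tau|\le1\}}.
\]
The last term gives a gain of at least $c\ell^{-2}$ in \eqref{rays}. In the remaining integrals, whose integrands are $(e^{(1-s)\tau}-1-\frac\tau{2\ell})w$, we replace $P$ by $\{|\tau|>\delta\}$. Adding the tail $\tau\le-\ell/2$ costs $O(r^{-\eps})$. If $s<\frac12$, we also add an interval of length $O(\delta^2)$ next to $-\delta$. The integrand is $O(\delta^{-1-2s})$ there, so this costs $O(\delta^{1-2s})=O(r^{-\eps})$. The odd terms now cancel, and
\[
\frac12r^{2s}T(x)\ge\sum_{j=1}^{2k-1}\big((-1)^j-1\big)A_{1-s}(\theta_j)+\sum_{j=0}^{2k-1}\int_{|\tau|>\delta}\big(\cosh((1-s)\tau)-1\big)w(\tau,\theta_j)\ud\tau+\frac c{\ell^2}-Cr^{-\eps}.
\]
If $s\ge\frac12$, all the integrals are nonnegative and the one with $j=0$ tends to $+\infty$ as $\delta\to0$. We fix the constant $\delta<\frac12$ so that the two sums add up to at least $1$. If $s<\frac12$, removing the restriction $|\tau|>\delta$ costs $O(\delta^{1-2s})$, and by \eqref{Lambda2} the two sums become $\Lambda_k(s)$. Hence
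\[
\frac12r^{2s}T(x)\ge\Lambda_k(s)+\frac c{(\log r)^2}-Cr^{-\eps}.
\]
In both cases $T(x)>0$ for large $r$.
\end{proof}

\subsection{Finite index and conclusion}\label{sec4.3}

\begin{prop}\label{finite}
Under assumption \eqref{hyp}, $u_k$ has finite Morse index.
\end{prop}

\begin{proof}
Let $B$ be a ball centered at the origin outside of which $T\ge0$. Given $\xi\in C_c^\infty(\bR^2)$, put $f:=\xi/\Psi$. By \eqref{GS},
\[
Q(\xi)=\frac12\iint\Psi\Psi'(f-f')^2K+\int f^2\,\Psi J\Psi .
\]
In the double integral we keep only $B\times B$ and $\cP\setminus(B\times B)$. On the second set $|x-y|$ is bounded from below, and we use the elementary inequality
\[
(f-f')^2\ge f^2\Big(1-\frac{\varphi(|y|)}{\varphi(|x|)}\Big)+(f')^2\Big(1-\frac{\varphi(|x|)}{\varphi(|y|)}\Big).
\]
After symmetrization, the coefficient of $f^2\Psi$ is exactly $T$ outside $B$, and it is bounded in $B$. Since $\Psi$ is bounded above and below by positive constants in $B$, we obtain
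\[
Q(\xi)\ge c\iint_{B\times B}(f-f')^2K-C\int_Bf^2 .
\]
The embedding $H^s(B)\subset L^2(B)$ is compact. So the right-hand side is nonnegative as soon as $f|_B$ satisfies finitely many linear conditions, and the index of $Q$ is finite.
\end{proof}

We can now state the main theorem. For $s<\frac12$, let $N(s)$ denote the supremum of the number of ends among all blow-downs of finite index solutions to \eqref{eq}.

\begin{thm}\label{main}
Let $s\in(0,1)$, and let $s_*\in(\frac38,\frac12)$ be the root of \eqref{threshold}.
\begin{enumerate}[(i)]
\item If $s<s_*$, every bounded solution to \eqref{AC} in $\bR^2$ of finite Morse index is 1D.
\item If $s\ge s_*$, the saddle solution $u_2$ has finite Morse index and is not 1D. More generally, $u_k$ has finite Morse index if and only if either $s\ge\frac12$, or $s<\frac12$ and $\Lambda_k(s)\ge0$.
\item $N(s)$ is finite for every $s<\frac12$, and $(1-2s)^{1/2}N(s)\to1$ as $s\uparrow\frac12$.
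\end{enumerate}
\end{thm}

\begin{proof}
Let $s<s_*$, and let $u\not\equiv\pm1$ have finite index. By Proposition \ref{hardy} and Proposition \ref{cones} (ii), every blow-down of $u$ is a half-plane. If the hypothesis of Lemma \ref{quoted} (ii) failed along some $R_j\to\infty$, Lemma \ref{quoted} (i) would give a contradiction along a subsequence. Hence $u$ is 1D, which is (i).

In (ii), the sufficiency of the condition is Proposition \ref{finite}. For necessity, let $s<\frac12$ and let $u_k$ have finite index. Its blow-down is $\{\sin k\theta>0\}$, so $\Lambda_k(s)\ge0$ by Proposition \ref{hardy}. The statement on $u_2$ follows from Proposition \ref{cones} (i).

In (iii), the upper bounds follow from Proposition \ref{hardy} and Proposition \ref{cones} (iii), (iv). The lower bound follows from Proposition \ref{cones} (iv) and part (ii).
\end{proof}

\begin{rem}
The numerical value $s_*\approx0.458$ is not used in the proofs. At $s=s_*$ the leading term $\Lambda_2$ vanishes, and the index of $u_2$ is finite because of the factor $(\log\rho)^{1/2}$ in $\varphi$, as in the classical critical Hardy inequality.
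\end{rem}

\begin{rem}
Theorem \ref{main} decides when the index of $u_k$ is finite, but does not compute it. It also does not classify the finite index solutions for $s\ge s_*$.
\end{rem}

\appendix

\section{Computation of the angular integrals}\label{appA}

\begin{proof}[Proof of Lemma \ref{integrals}]
Step 1. For $|\beta|<a$, the substitution $t=e^\tau$ gives
\begin{equation}\label{beta}
\int_\bR\cosh(\beta\tau)\big(2\cosh\tfrac\tau2\big)^{-2a}\ud\tau=\Be(a+\beta,a-\beta),
\end{equation}
and (i) follows. The same substitution shows that
\[
A_{1-s}(\theta)-\cos\theta\,A_s(\theta)=\int_0^\infty\frac{(t-\cos\theta)\ud t}{(1+t^2-2t\cos\theta)^{1+s}}=\frac1{2s}.
\]
As $\theta\to0$ we have $(1-\cos\theta)A_s(\theta)=O(\theta^{1-2s})\to0$, and the identity becomes $\tilde H-H=\frac1{2s}$. This is (ii).

Step 2. For $|\beta|<a<\frac12$, the reflection formula yields
\[
\int_\bR\cosh(\beta\tau)\,\big|2\sinh\tfrac\tau2\big|^{-2a}\ud\tau=\Be(a+\beta,1-2a)+\Be(a-\beta,1-2a)=\frac{\cos\pi\beta}{\cos\pi a}\Be(a+\beta,a-\beta).
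\]
Subtract the case $\beta=0$ from the case $\beta=s$. The resulting integral is analytic in $a$ for $s<\operatorname{Re}a<\frac32$. Evaluating the continued identity at $a=1+s$ gives (iii).

Step 3. Let $a=1+s$ and $q=\cos\frac\theta2$, so that $w=(4\cosh^2\frac\tau2-4q^2)^{-a}$. Expanding in powers of $q^2$ and using \eqref{beta}, we find
\begin{equation}\label{hyper}
\frac{A_0(\theta)}{b_s}=\sum_{m=0}^\infty\frac{q^{2m}}{m!}\prod_{i=0}^{m-1}\frac{(a+i)^2}{a+i+\frac12}.
\end{equation}
Each coefficient is nondecreasing in $a$. At $a=1$ the sum is $\frac{\arcsin q}{q\sqrt{1-q^2}}=\omega(\theta)$. Finally, $\omega(\pi-x)=x/\sin x$ has a Taylor series in $x^2$ with positive coefficients and constant term $1$. This proves (iv).
\end{proof}

\section{Construction of the saddle solutions}\label{appB}

\begin{proof}[Proof of Lemma \ref{saddle}]
Step 1. A comparison principle. The resolvent $(L+2)^{-1}$ is the convolution with a radial kernel $G>0$ such that $\int G=\frac12$ and $\int_{|z|>\rho}G\le C\rho^{-2s}$. By Bochner's subordination, $G$ is a positive mixture of Gaussian kernels. Let $S$ be a sector of opening $\pi/k$. Let $f$ be bounded, odd across both sides of $S$, and nonnegative in $S$. Then $e^{t\Delta}f$ vanishes on $\pt S$, so it is nonnegative in $S$ by the maximum principle. Hence
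\begin{equation}\label{comp}
G*f\ge0\quad\text{in }S.
\end{equation}
If in addition $f$ is smooth and $f(x)=0$ at a point $x\in S$, then $Lf(x)=-c\int_0^\infty t^{-1-s}e^{t\Delta}f(x)\ud t\le0$.

Step 2. Monotone iteration. The function $F(v):=3v-v^3$ is odd and increasing on $[-1,1]$, with $F(1)=2$. Define
\[
v_0:=\sgn(\sin k\theta),\qquad v_{m+1}:=G*F(v_m).
\]
All $v_m$ satisfy $|v_m|\le1$ and (i). For functions with these symmetries, (ii) is equivalent to
\[
v(r,\theta+\alpha)-v(r,\theta-\alpha)\ge0\quad\text{for }|\theta|<\tfrac\pi{2k}\text{ and all small }\alpha>0.
\]
This difference is odd across the lines $\theta=\pm\frac\pi{2k}$. Since $G$ commutes with rotations, \eqref{comp} shows that all $v_m$ satisfy (ii). In $S^+:=\{0<\theta<\pi/k\}$ we have $0\le v_1\le v_0$, and by \eqref{comp} the sequence decreases there. Its limit $u$ satisfies $u=G*F(u)$. So $u$ is a solution with properties (i) and (ii).

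Step 3. Decay. Fix $\phi\in C_c^\infty(\bR^2)$ with $0<\phi\le\phi(0)=1$ in $B_1$ and $\phi=0$ outside $B_1$. Since $L\phi<0$ on $\pt B_1$, there is $c_0>0$ such that $L\phi\le-c_0$ on $B_1\cap\{\phi\le c_0\}$. Let $x_0\in S^+$, $d:=\dist(x_0,\Gamma_k)$ and $\rho:=d/M_1$. Let $\underline u$ be the function that is odd across the lines of $\Gamma_k$ and is given in $S^+$ by
\[
\underline u=\mu\,\phi\Big(\frac{x-x_0}\rho\Big),\qquad\mu:=1-M_2\rho^{-2s}.
\]
The constants $M_1\ge2$ and $M_2$ are chosen below, and we assume $d$ so large that $\mu\ge\frac12$. In $B_\rho(x_0)$,
\[
L\underline u\le\mu\rho^{-2s}\Big((L\phi)\Big(\frac{x-x_0}\rho\Big)+CM_1^{-2-2s}\Big),
\]
where the last term accounts for the reflected copies. For large $M_1$, the right-hand side is nonpositive where $\phi\le c_0$. Where $\phi>c_0$, it is at most $C\rho^{-2s}$, while $\underline u-\underline u^3\ge\frac12c_0M_2\rho^{-2s}$. In the rest of $S^+$ we have $L\underline u\le0$ by Step 1. Thus for large $M_2$ we have $L\underline u\le\underline u-\underline u^3$ in $S^+$.

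By \eqref{comp}, $\underline u\le G*F(\underline u)$ in $S^+$. By induction $v_m\ge\underline u$ there for all $m$, and so $1-u(x_0)\le Cd^{-2s}$. For bounded $d$ this estimate is trivial. Finally,
\[
\nabla u=G*\big(3(1-u^2)\nabla u\big),\qquad D^2u=G*\big(3(1-u^2)D^2u-6u\,\nabla u\otimes\nabla u\big).
\]
Splitting these convolutions at $|z|=d/2$ gives the bound for $\nabla u$ in (iii), and then the bound for $D^2u$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACM} F. Alessio, A. Calamai and P. Montecchiari, Saddle-type solutions for a class of semilinear elliptic equations, \emph{Adv. Differential Equations} 12 (2007).

\bibitem{CC} X. Cabr\'e and E. Cinti, Sharp energy estimates for nonlinear fractional diffusion equations, \emph{Calc. Var. Partial Differential Equations} 49 (2014).

\bibitem{CCS} X. Cabr\'e, E. Cinti and J. Serra, Stable solutions to the fractional Allen--Cahn equation in the nonlocal perimeter regime, arXiv:2111.06285.

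\bibitem{CS} X. Cabr\'e and Y. Sire, Nonlinear equations for fractional Laplacians II: existence, uniqueness, and qualitative properties of solutions, \emph{Trans. Amer. Math. Soc.} 367 (2015).

\bibitem{CSM} X. Cabr\'e and J. Sol\`a-Morales, Layer solutions in a half-space for boundary reactions, \emph{Comm. Pure Appl. Math.} 58 (2005).

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre and O. Savin, Nonlocal minimal surfaces, \emph{Comm. Pure Appl. Math.} 63 (2010).

\bibitem{Cas} M. Caselli, Stable $s$-minimal cones in $\bR^2$ are flat for $s\sim0$, \emph{Nonlinear Anal.} (2025).

\bibitem{CFS} M. Caselli, E. Florit-Simon and J. Serra, Yau's conjecture for nonlocal minimal surfaces, arXiv:2306.07100.

\bibitem{Cinti} E. Cinti, Saddle-shaped solutions for the fractional Allen--Cahn equation, \emph{Discrete Contin. Dyn. Syst. Ser. S} 11 (2018).

\bibitem{CSV} E. Cinti, J. Serra and E. Valdinoci, Quantitative flatness results and BV-estimates for stable nonlocal minimal surfaces, \emph{J. Differential Geom.} 112 (2019).

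\bibitem{DFP} H. Dang, P. C. Fife and L. A. Peletier, Saddle solutions of the bistable diffusion equation, \emph{Z. Angew. Math. Phys.} 43 (1992).

\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, Nonlocal $s$-minimal surfaces and Lawson cones, \emph{J. Differential Geom.} 109 (2018).

\bibitem{DSV} S. Dipierro, J. Serra and E. Valdinoci, Improvement of flatness for nonlocal phase transitions, \emph{Amer. J. Math.} 142 (2020).

\bibitem{FLS} R. L. Frank, E. H. Lieb and R. Seiringer, Hardy--Lieb--Thirring inequalities for fractional Schr\"odinger operators, \emph{J. Amer. Math. Soc.} 21 (2008).

\bibitem{KLP} M. Kowalczyk, Y. Liu and F. Pacard, The space of 4-ended solutions to the Allen--Cahn equation in the plane, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 29 (2012).

\bibitem{MSW} V. Millot, Y. Sire and K. Wang, Asymptotics for the fractional Allen--Cahn equation and stationary nonlocal minimal surfaces, \emph{Arch. Ration. Mech. Anal.} 231 (2019).

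\bibitem{SV} O. Savin and E. Valdinoci, $\Gamma$-convergence for nonlocal phase transitions, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 29 (2012).

\bibitem{Sch} M. Schatzman, On the stability of the saddle solution of Allen--Cahn's equation, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 125 (1995).

\bibitem{Energy} Sharp energy estimates for finite Morse index solutions of the fractional Allen--Cahn equation, preprint, arXiv:2612.28746.

\bibitem{SiV} Y. Sire and E. Valdinoci, Fractional Laplacian phase transitions and boundary reactions: a geometric inequality and a symmetry result, \emph{J. Funct. Anal.} 256 (2009).

\bibitem{SZ} P. Sternberg and K. Zumbrun, Connectivity of phase boundaries in strictly convex domains, \emph{Arch. Ration. Mech. Anal.} 141 (1998).

\bibitem{Tho} J. Thompson, Stable, $s$-minimal cones in $\bR^3$ are flat, arXiv:2612.44703.

\bibitem{WW} K. Wang and J. Wei, Finite Morse index implies finite ends, \emph{Comm. Pure Appl. Math.} 72 (2019).

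\end{thebibliography}

\end{document}
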